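\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{definition}{\smallskip\noindent{\bf Definition\/}:}{\smallskip\par}
\newenvironment{examples}{\smallskip\noindent{\bf Examples\/}.}{\smallskip\par}
\newenvironment{remark}{\smallskip\noindent{\bf Remark\/}.}{\smallskip\par}
\newenvironment{remarks}{\smallskip\noindent{\bf Remarks\/}.}{\smallskip\par}
\newenvironment{proof}{\noindent{\bf Proof\/}.}{{ $\Box$}\smallskip\par}
\newenvironment{Proof}{\noindent{\bf Proof\/}}{{ $\Box$}\smallskip\par}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
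\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sind}{sind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\title{Indices of 1-forms and the holomorphic\\ Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction (\rm topological versus holomorphic Euler characteristic)}

The indices of the zeros of a 1-form are local terms of the topological Euler characteristic. Ebeling and Gusein-Zade \cite{EGZ} extended this relation to varieties with isolated singularities. They also defined and computed the index of a holomorphic 1-form on an isolated complete intersection singularity ({\bf icis}).

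On a projective manifold both sides of the Poincar\'e--Hopf formula have a finer structure. The Euler characteristic is an alternating sum of the numbers $\chi(\Omega^i)$. A holomorphic 1-form is closed, so an isolated zero is a critical point of a function and its index is the number of elements of a spectrum. (The link between indices and mixed Hodge structures goes back to V.I.Arnold \cite{Ar}.) We show that these two refinements are related.

Let $Y$ be a projective manifold of dimension $n$ with a finite map $a$ to an abelian variety, and let $\omega$ be the pull-back of a general holomorphic 1-form. For a zero $P$ of $\omega$, let $\Sp(P)\subset(0,n)$ be its spectrum and let $s=s(P)$ be the rank of $da$ at $P$. We prove that
\begin{equation}\label{intro}
\chi(Y,\Omega^n_Y)\ \ge\ \sum_{P}\ \sum_{\beta\in\Sp(P)}
\frac{(1+s/2-\beta)_+^{\,s+1}}{(s+1)!},
\end{equation}
where $t_+=\max(t,0)$. This is the smooth case of Theorem~\ref{main}, which holds for every variety of maximal Albanese dimension, with arbitrary singularities and arbitrary ramification. There the spectrum is replaced by jumping numbers of multiplier modules.

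For curves, (\ref{intro}) is an equality, namely the Riemann--Hurwitz formula. In every dimension it is an equality for smooth divisors in abelian varieties and for simple cyclic covers of abelian varieties with a smooth branch divisor. The same method shows that, on an $n$-dimensional subvariety of an abelian variety with only {\bf icis}, the sum of the indices of \cite{EGZ} is at most $(n+1)!$ times the Euler characteristic of the dualizing sheaf (Theorem~\ref{icis}). This bound is sharp as well.

The inequality $\chi(Y,\Omega_Y^n)\ge0$ is due to Green and Lazarsfeld \cite{GL}. The case of equality was studied in \cite{EL} and \cite{CDJ}, and lower bounds in terms of the irregularity were given in \cite{PP} and \cite{LP}. The topological counterpart of Theorem~\ref{main} is the index formula of Franecki and Kapranov \cite{FK}. We do not know of an earlier lower bound for $\chi(Y,\Omega_Y^n)$ by local Hodge invariants of the zeros.

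The proof goes through reduction modulo a large prime $p$. Differential operators and the Cartier operator produce many sections of the Frobenius pull-back of $a_*\Omega^n_Y$, while the number of all its sections is governed by $\chi(Y,\Omega_Y^n)$. Operators of order less than $p$ and the Cartier isomorphism are used in \cite{Yau} to compare the geometric genus and the Milnor number of a hypersurface singularity, and Frobenius powers are used in \cite{MZ} to compare the Milnor and Tjurina numbers. We also use an observation of Musta\c{t}\u{a}, Takagi and Watanabe \cite{MTW} on Bernstein polynomials modulo $p$, and the counting method of Newton--Okounkov bodies (\cite{KK}, \cite{LM}).

\section{Spectral indices on singular varieties}

Let $A$ be a complex abelian variety of dimension $g$ and let $V=H^0(A,\Omega^1_A)$, so that $T^*A=A\times V$. Subvarieties are closed and irreducible. For a subvariety $B\subset A$, let $\Lambda_B\subset A\times V$ be its conormal variety. It has dimension $g$. Let $\gamma(B)$ be the degree of the projection $\Lambda_B\to V$, taken to be zero if the projection is not dominant. Thus $\gamma(B)$ is the number of zeros of a general form $\omega\in V$ on the smooth part of $B$, and all these zeros are nondegenerate. For a point one has $\gamma=1$, and $\gamma(A)=0$.

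Let $Y$ be a connected projective manifold of dimension $n\ge1$ and let $a:Y\to A$ be generically finite onto its image $X$. For instance, $Y$ can be a resolution of any variety which is finite over $A$. Put
$$
\cF=a_*\Omega^n_Y,\qquad \chi^h(Y)=\chi(Y,\Omega^n_Y).
$$
Neither changes if $Y$ is replaced by another smooth birational model.

Let $B\subset X$ be a subvariety. We write $\cO$ for the local ring of $A$ at the generic point of $B$, $I$ for its maximal ideal, $K=\CC(B)$ for its residue field, and $\cF_B$ for the stalk of $\cF$. If $B\ne X$, choose a model $Y'$ on which, over ${\rm Spec}\,\cO$, the ideal $I$ defines a divisor $\sum d_EE$ with simple normal crossings. For $\eta\in\cF_B$ put
$$
w(\eta)=\min_E\frac{\ord_E\eta+1}{d_E}>0.
$$
If $B=X$, put $w(\eta)=0$ for $\eta\ne0$. In both cases $w(0)=\infty$. Let
$$
\cF^t=\{\eta\in\cF_B:w(\eta)\ge t\},\qquad \cF^{>t}=\{\eta\in\cF_B:w(\eta)>t\}.
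$$
For $B\ne X$, the module $\cF^{>t}$ is the multiplier module of $I^t$, and so it does not depend on $Y'$. One has $I\cF^t\subset\cF^{t+1}$.

\begin{definition}
Let $s=\dim B$ and $m(B,\alpha)=\dim_K\cF^\alpha/\cF^{>\alpha}$. The {\em spectral index} of $B$ is
$$
\sind B=\sum_{0\le\alpha<1}m(B,\alpha)\,\frac{(1-\alpha)^{s+1}}{(s+1)!}.
$$
\end{definition}

We regard $\sind B$ as the contribution of each of the $\gamma(B)$ zeros of a general 1-form on $B$.

\begin{theorem}\label{main}
One has
$$
\chi^h(Y)\ \ge\ \sum_{B\subset X}\gamma(B)\cdot\sind B,
$$
where the sum is over all subvarieties of $X$, including $X$ itself.
\end{theorem}

The proof is given in Section~\ref{secproof}. The terms of the two highest dimensions are explicit. One has $\sind X=\deg a/(n+1)!$. For a prime divisor $E\subset Y$ not contracted by $a$, let $d_E$ be the order along $E$ of the ideal of $a(E)$. This is the ramification index if $X$ is smooth at the generic point of $a(E)$. The divisor $E$ contributes $\deg(a|_E)$ to $m(a(E),i/d_E)$ for $0<i<d_E$. This gives a Riemann--Hurwitz inequality in every dimension.

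\begin{corollary}\label{RH}
$$
\chi^h(Y)\ \ge\ \frac{\deg a\cdot\gamma(X)}{(n+1)!}
+\sum_E\frac{\deg(a|_E)\cdot\gamma(a(E))}{n!}\sum_{i=1}^{d_E-1}\Bigl(\frac{i}{d_E}\Bigr)^n .
$$
\end{corollary}

\begin{examples}
{\bf 1)} For $n=1$ the right hand side is one half of the number of zeros of $a^*\omega$, counted with multiplicities. Hence equality holds.

{\bf 2)} If $Y=X$ is a smooth ample divisor, then $\gamma(X)=X^{n+1}$ and $\chi^h(Y)=X^{n+1}/(n+1)!$. Equality holds.

{\bf 3)} Let $n=g\ge2$ and let $Y\to A$ be the cyclic cover of degree $d$ branched along a smooth divisor $B\in|dL|$, with $L$ ample. Then $\gamma(B)=d^nL^n$ and $\chi^h(Y)=\sum_{i=1}^{d-1}i^nL^n/n!$. Equality holds again.

{\bf 4)} Let $n=g=2$ and let $Y$ resolve the double cover branched along an irreducible curve $B\in|2L|$ whose only singularity is an ordinary point $P$ of multiplicity $2l+1$. Then $\chi^h(Y)=L^2/2-l(l-1)/2$, $\gamma(B)=4L^2-2l(2l+1)$ and $m(P,1/2)=l$. The singular point contributes $l/2$, and the sum in Theorem~\ref{main} is $\chi^h(Y)-l/4$.
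\end{examples}

We shall need the following form of the Bertini theorem. Let $B\ne X$ and $f\in I$. On $Y'$ one has ${\rm div}\,f=\sum d_EE+H$. The restriction of $H$ to $\bigcup E$ depends only on the class of $f$ in $I/I^2$, and these restrictions form a linear system without base points. If the class lies in a suitable dense open cone in $I/I^2$, then $H+\sum E$ is a reduced divisor with simple normal crossings. In this case we call $f$ {\em general}. Since $\lfloor tH\rfloor=0$ for $t<1$,
\begin{equation}\label{bertini}
\mbox{the multiplier module of $f^t$ is equal to $\cF^{>t}$ for $0<t<1$.}
\end{equation}

\section{The spectral index at a smooth point}

The spectrum of an isolated critical point of a function of $n$ variables is normalized to lie in $(0,n)$. A nondegenerate point has spectrum $\{n/2\}$. For an isolated zero $P$ of a closed holomorphic 1-form, $\Sp(P)$ denotes the spectrum of a local primitive. Its number of elements, counted with multiplicities, is the index of the zero.

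Let $Y^\circ\subset Y$ be the union of the finite fibres of $a$. It is a dense open set.

\begin{theorem}\label{smooth}
For a general $\omega\in V$, the form $a^*\omega$ has finitely many zeros in $Y^\circ$. The inequality {\rm(\ref{intro})} holds with the sum taken over these zeros.
\end{theorem}

\begin{proof}
Divide $Y^\circ$ into finitely many smooth irreducible strata $S$ such that $a|_S$ is an immersion and the differential of $a:Y\to A$ has constant rank along $S$. This rank is at least $\dim S$. The set
$$
Z_S=\{(P,\omega)\in S\times V:\ a^*\omega(P)=0\}
$$
has dimension $g+\dim S-{\rm rk}\,da\le g$. So a general $\omega$ has zeros only on strata with ${\rm rk}\,da=\dim S$. Fix such a stratum, let $s=\dim S$, and let $B$ be the closure of $a(S)$. At a general point of $S$, the form $a^*\omega$ vanishes exactly when $\omega|_B$ does. Hence there are $\deg(S/B)\,\gamma(B)$ zeros on $S$.

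For each of them, $(P,\omega)$ is a general point of $Z_S$. In particular it is not in the closure of any other $Z_{S'}$, and $a(P)$ is a nondegenerate zero of $\omega|_B$. If $s=n$, then $B=X$ and $\Sp(P)=\{n/2\}$. These zeros contribute $\gamma(X)\sind X$ to (\ref{intro}).

Let $s<n$. Choose local analytic coordinates $(u,x)$ on $A$ at $a(P)$ with $B=\{x=0\}$, and $(u,v)$ on $Y$ at $P$ with $S=\{v=0\}$. Write a primitive of $\omega$ as
$$
\ell=Q(u)+\sum c_i(u,x)x_i.
$$
The function $Q$ has a nondegenerate critical point. The pull-back of $\ell$ is $Q(u)+G(u,v)$, where $G(u,0)=0$.

Suppose that $\partial G/\partial v=0$ at a point close to $P$. There the covector
$$
\sum_i\frac{\partial\ell}{\partial x_i}\Bigl(dx_i-\sum_j\frac{\partial x_i(u,v)}{\partial u_j}\,du_j\Bigr)
$$
annihilates the image of $da$ and is close to $\omega$. By the choice of $(P,\omega)$ the point lies on $S$. It follows that, in a fixed neighbourhood of the origin, the functions $Q(u)+G(\tau u,v)$, $|\tau|\le1$, have no critical point other than the origin. So they have constant Milnor number and constant spectrum \cite{St}. Therefore
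$$
\Sp(P)=\Sp\bigl(G(0,\cdot)\bigr)+s/2.
$$

The multiplicity of $\alpha\in(0,1)$ in the spectrum of an isolated critical point is the jump at $\alpha$ of the colength of its multiplier ideal (\cite{Va}, \cite{Bu}). The function $G(0,\cdot)$ is a general element of the restriction of the ideal of $B$ to the slice $\{u=0\}$, and this slice is general. By the argument for (\ref{bertini}), the multiplicity is the length $m_S(\alpha)$ of $\cJ((I\cO_Y)^{\alpha-\eps})/\cJ((I\cO_Y)^{\alpha})$ at the generic point of $S$.

Since $a$ is finite over the generic point of $B$, one has $m(B,\alpha)=\sum\deg(S/B)\,m_S(\alpha)$, the sum being over all components of $a^{-1}(B)$ which dominate $B$. Thus the zeros on the strata over $B$ contribute at most $\gamma(B)\sind B$ to (\ref{intro}). Now apply Theorem~\ref{main}.
\end{proof}

\begin{remark}
For $s=0$ the local term in (\ref{intro}) is the spectral genus of Eriksson and Freixas i Montplet \cite{EF}.
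\end{remark}

\begin{corollary}\label{severi}
Suppose that $a$ is finite and that $da$ has rank at least $n-1$ at the zeros of $a^*\omega$ for a general $\omega\in V$. Then the topological Euler characteristic $e(Y)$ satisfies
$$
(-1)^ne(Y)\le 2^n\,n!\,\chi^h(Y).
$$
Equality holds for double covers of $A$ branched along a smooth ample divisor.
\end{corollary}

\begin{proof}
The left hand side is the sum of the indices of the zeros. A zero with $s=n$ has index $1$ and contributes $1/(n+1)!\ge1/(2^nn!)$ to (\ref{intro}). A zero with $s=n-1$ is of type $A_{d-1}$ for some $d$. By convexity it contributes $\sum_{i=1}^{d-1}(i/d)^n/n!\ge(d-1)/(2^nn!)$. The last assertion is Example~3 with $d=2$, or Example~1 if $n=1$.
\end{proof}

\section{Sections of a Frobenius pull-back}

We shall choose finitely many objects over $\CC$: varieties, maps, coherent sheaves, rational sections, differential operators, and identities between them. They are all defined over a finitely generated ring $T\subset\CC$. A {\em reduction} is the fibre over a homomorphism $T\to k$, where $k$ is the algebraic closure of the field with $p$ elements. We localize $T$ so that reduction preserves smoothness, irreducibility, ranks, non-vanishing, and the finitely many direct images which occur. Reductions are denoted by the same letters.

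All but finitely many primes occur. We use only large primes $p\equiv1\pmod M$, for a sufficiently divisible $M$, and let $p$ tend to infinity with all choices fixed. The absolute Frobenius map is denoted by $F$.

\begin{lemma}\label{upper}
Let $\cG$ be a coherent sheaf on $A$ and let $\varkappa=h^0(\cG\otimes P)$ for a general $P\in\Pic^0A$. Let $L$ be very ample. Then the reductions satisfy
$$
h^0(F^*\cG)\le h^0(F^*\cG\otimes L)\le\varkappa\,p^g+O(p^{g-1}).
$$
\end{lemma}

\begin{proof}
The first inequality comes from multiplication by a general section of $L$. By semicontinuity we may assume that, in every reduction, $h^0(\cG\otimes P)\le\varkappa$ for general $P$ and $h^0(\cG\otimes L\otimes P)\le c$ for all $P$, with $c$ independent of the reduction.

The bundle $F_*\cO_A$ is translation invariant of rank $p^g$, so it has a filtration with quotients in $\Pic^0A$ \cite{Mu}. Also $h^0(F^*\cG')=h^0(\cG'\otimes F_*\cO_A)$ for any coherent $\cG'$. Take a general $P$ and put
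$$
L_1=L\otimes P^{-p},\qquad f(j)=h^0\bigl(F^*(\cG\otimes P)\otimes L_1^j\bigr).
$$
Then $f(0)\le\varkappa p^g$, $f(p)\le cp^g$, and $f(1)=h^0(F^*\cG\otimes L)$.

Two general sections of $L_1$ form a regular sequence on $F^*\cG$. Their Koszul complex gives $2f(j)\le f(j-1)+f(j+1)$. Hence $f(1)\le f(0)+f(p)/p$.
\end{proof}

The next two lemmas will provide lower bounds. We write $|\theta|=\theta_1+\dots+\theta_r$.

\begin{lemma}\label{convex}
Let $\Sigma\subset\RR^r_{\ge0}\times\RR^s$ be a closed convex cone whose projection $\theta$ to $\RR^r_{\ge0}$ is surjective with compact fibres. For $0<\tau\le1$,
$$
\vol\bigl(\Sigma\cap\{\theta_1\le\tau,\ \theta_2,\dots,\theta_r\le1\}\bigr)
\ \ge\ \frac{\tau^{s+1}}{(s+1)!}\,(r+s)!\,\vol\bigl(\Sigma\cap\{|\theta|\le1\}\bigr).
$$
\end{lemma}

\begin{proof}
For $s=0$ both sides equal $\tau$. For $s>0$ write the volume of the fibre over $\theta$ as $v(\theta)^s$. By the Brunn--Minkowski inequality $v$ is concave. It is nonnegative and homogeneous of degree one, and hence nondecreasing in each variable.

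Let $U_1,\dots,U_r$ be uniform on $[0,1]$ and let $G_1,\dots,G_r$ have density $te^{-t}$ on $t>0$, all independent. The products $G_iU_i$ have density $e^{-t}$, and $\EE\,G_i^s=(s+1)!$. By homogeneity,
$$
(r+s)!\,\vol\bigl(\Sigma\cap\{|\theta|\le1\}\bigr)=\int v(\theta)^se^{-|\theta|}d\theta
=\EE\,v(G_1U_1,\dots,G_rU_r)^s .
$$
For a fixed interior point $U$, there is a linear function $\sum l_i\theta_i\ge v(\theta)$ with equality at $U$. Its coefficients are nonnegative. By Minkowski's inequality the expectation over the $G_i$ is at most
$$
\EE\Bigl(\sum l_iU_iG_i\Bigr)^s\le(s+1)!\,v(U)^s.
$$
So the right hand side of the lemma is at most $\tau^{s+1}\EE\,v(U)^s$. The left hand side is $\tau\,\EE\,v(\tau U_1,U_2,\dots,U_r)^s$, which is at least $\tau\,\EE\,v(\tau U)^s=\tau^{s+1}\EE\,v(U)^s$.
\end{proof}

Let $K$ be the function field of a variety of dimension $s$, and let $r=g-s\ge1$. The {\em leading term} $b_\beta y^\beta$ of a homogeneous polynomial $b\in K[y_1,\dots,y_r]$ is taken in the lexicographic order with $y_1>\dots>y_r$.

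\begin{lemma}\label{count}
Let $\cA\subset K[y_1,\dots,y_r]$ be a graded $\CC$-algebra which contains all $y_i$ and has $\cA_0=\CC$. Suppose that every element of $K$ is a ratio of two homogeneous elements of $\cA$, and that $\dim\cA_j=(\gamma+o(1))j^{g-1}/(g-1)!$.

For every $\eps>0$ there are finitely many homogeneous elements of $\cA$ with the following property. Let $0<\tau\le1$ and $c\ge0$. Among the reductions of their products there are at least
$$
\Bigl((\gamma-\eps)\frac{\tau^{s+1}}{(s+1)!}-o(1)\Bigr)p^g
$$
polynomials whose leading terms $b_\beta y^\beta$ are linearly independent over $k$ and satisfy $\beta_1<\tau p-c$ and $\beta_i<p-c$ for all $i$.
\end{lemma}

\begin{proof}
Local parameters at a smooth point of the variety give a lexicographic valuation $\nu_0:K^*\to\ZZ^s$. Put $\nu(b)=(\beta,\nu_0(b_\beta))$, where $b_\beta y^\beta$ is the leading term of $b$. The map $\nu$ is additive on products, and it takes exactly $\dim\cA_j$ values on $\cA_j\setminus\{0\}$. Its values on $\cA$ form a semigroup $\Gamma$. By the hypotheses, $\Gamma$ generates the group $\ZZ^g$.

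Counting lattice points shows that the part $|\theta|\le1$ of the convex cone spanned by $\Gamma$ has volume at least $\gamma/g!$. So there is a finite set $\Gamma_0\subset\Gamma$ which contains all $\nu(y_i)$, generates $\ZZ^g$, and spans a cone $\Sigma$ with
$$
\vol(\Sigma\cap\{|\theta|\le1\})\ge(\gamma-\eps)/g!.
$$
By Khovanskii's theorem \cite{Kh}, the semigroup generated by $\Gamma_0$ contains a translate of $\Sigma\cap\ZZ^g$.

Choose elements of $\cA$ whose values make up $\Gamma_0$. We may assume that reduction preserves these values. It then preserves the values of all their products. Polynomials with different values have linearly independent leading terms. It remains to count lattice points in $\Sigma$ and to apply Lemma~\ref{convex}.
\end{proof}

\section{Differential operators and the Cartier operator}\label{secproof}

In this section we prove Theorem~\ref{main}. All terms of the sum are nonnegative, so we may restrict it to a finite set $\cB$ of subvarieties with $\gamma(B)>0$. Fix an affine open set $U\subset A$ which meets all of them.

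By generic vanishing (\cite{GL}, \cite{Ha}), $H^i(Y,\Omega^n_Y\otimes a^*P)=0$ for $i>0$ and general $P\in\Pic^0A$. So Lemma~\ref{upper} gives
\begin{equation}\label{up}
h^0(F^*\cF)\le\chi^h(Y)\,p^g+O(p^{g-1}).
\end{equation}
We shall construct sections of $F^*\cF$ from sections of a $\cD$-module.

Let $\cD$ be the sheaf of differential operators on $A$, and let $R=\CC[\xi_1,\dots,\xi_g]$ be the ring of invariant operators. It is also the ring of polynomial functions on $V$. We view a section $\varphi=\sum\eta_i\otimes D_i$ of the right $\cD$-module $\cF\otimes_{\cO_A}\cD$ as the operator
$$
h\longmapsto\varphi(h)=\sum a^*(D_ih)\,\eta_i
$$
from functions on $A$ to $n$-forms on $Y$. Call $\varphi$ {\em exact} if $\varphi=d\circ\zeta$, where $\zeta$ is an operator of the same kind whose coefficients are rational $(n-1)$-forms.

Let $\cM$ be the quotient of $\cF\otimes\cD$ by the exact operators. Let $\cM_j\subset\cM$ be the image of the operators of order at most $j$. The module $\cM$ is coherent, and this is a good filtration. If $Y_0\subset Y$ is a dense affine open set, then $\cM$ is a subquotient of the top $\cD$-module direct image of $\Omega^n_{Y_0}$. Hence $\cM$ is holonomic (see \cite[Chapter~3]{HTT}).

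\begin{lemma}\label{approx}
Let $\psi\in\cM_j(U)$ and $l\ge1$. There exist a homogeneous $q\in R\setminus\{0\}$ and a global section $\varphi\in H^0(A,\cM)$ such that $\psi q-\varphi\in\cM_{j+\deg q-l}(U)$.
\end{lemma}

\begin{proof}
By iteration it is enough to treat $l=1$. The module $\gr\cM$ is a coherent sheaf on $A\times V$ with support of dimension at most $g$. Its support is therefore finite over the generic point of $V$. Hence both $H^1(A,\gr\cM)$ and the cokernel of $H^0(A,\gr\cM)\to H^0(U,\gr\cM)$ are graded torsion $R$-modules. In particular, after multiplication by a nonzero homogeneous element of $R$, the class of $\psi$ in $\gr\cM$ extends to $A$.

Let $N_i$ be the cokernel of $H^0(A,\cM_i)\to H^0(A,\gr_i\cM)$. The long exact sequences give
$$
h^1(\cM_i)\le h^1(\cM_{i-1})-\dim N_i+h^1(\gr_i\cM).
$$
The torsion module $H^1(A,\gr\cM)$ is finitely generated. Thus
$$
\sum_{i\le J}\dim N_i\le\sum_{i\le J}h^1(\gr_i\cM)=O(J^{g-1}).
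$$
So $\bigoplus N_i$ is a torsion $R$-module too. After one more multiplication the class lifts to a global section of $\cM$.
\end{proof}

The polynomial $q$ can be replaced by any nonzero homogeneous multiple. So one $q$ serves for any finite set of sections $\psi$.

Now pass to a reduction. The canonical bundle of $A$ is trivial, so duality for $F$ identifies $F^*\cF$ with the sheaf of additive maps
$$
\lambda:\cO_A\to\cF\quad\mbox{such that}\quad\lambda(c^ph)=c\,\lambda(h).
$$
Functions and vector fields act on these maps from the right, by composition. Let $C$ be the Cartier operator on $n$-forms on $Y$. It preserves regular forms and annihilates exact forms. For an operator $\varphi$ put
$$
\Phi(\varphi)=C\circ\varphi.
$$
Then $\Phi(\varphi D)=\Phi(\varphi)D$, and $\Phi$ vanishes on exact operators. A section of $\cM$ is given by finitely many operators with exact differences. Once these data are defined over $T$, it has a well defined image under $\Phi$. A global section of $\cM$ gives a global section of $F^*\cF$.

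To show that such sections are independent, we expand them along each $B\in\cB$. Let $s=\dim B$ and $r=g-s\ge1$. Choose invariant vector fields $v_1,\dots,v_r$ whose classes $y_1,\dots,y_r$ form a basis of the normal space $(I/I^2)^*$. Choose generators $x_1,\dots,x_r$ of $I$ with $v_i(x_j)\equiv\delta_{ij}\pmod I$.

If $B\ne X$, we arrange that $x_1$ is general in the sense of (\ref{bertini}). For this, take a general conormal covector at a general point of $B$, and choose $v_2,\dots,v_r$ in its kernel.

Complete the $x_i$ to \'etale coordinates $u_1,\dots,u_s,x_1,\dots,x_r\in\cO$. An operator $D$ of order at most $e$ has a symbol $\sigma_B(D)\in K[y_1,\dots,y_r]$, homogeneous of degree $e$. It is the restriction of the usual symbol to $\Lambda_B$.

Choose a splitting of $K$-vector spaces
$$
\cF_B/\cF^1=\bigoplus_{0\le\alpha<1}Q_\alpha,\qquad\dim_KQ_\alpha=m(B,\alpha),
$$
compatible with the filtration $\cF^t$. We only consider those $\alpha$ for which $Q_\alpha\ne0$, and we take $M$ divisible by their denominators. Let $\pr_\alpha$ be the projections.

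In the reduction, put $W_\alpha=\Hom_K(F_*K,Q_\alpha)$. Under composition with multiplications, it is a $K$-vector space of dimension $m(B,\alpha)$. The monomials $u^\delta x^\beta$ with all exponents less than $p$ form a basis of $\cO$ over $\cO^p$. So $\pr_\alpha\circ\lambda$ is described by the polynomial
$$
\lambda_{B,\alpha}=\sum_{0\le\beta_i<p}\lambda_\beta\,y^\beta\ \in\ W_\alpha[y]/(y_1^p,\dots,y_r^p),\qquad
\lambda_\beta(u^\delta)=\frac{\pr_\alpha\lambda(u^\delta x^\beta)}{\beta!}.
$$

\begin{definition}
The {\em weight} of the term $\lambda_\beta y^\beta$ of $\lambda_{B,\alpha}$ is the integer $|\beta|-(p-1)\alpha$. We write $\deg_B\lambda$ for the largest weight of a nonzero term in any of the $\lambda_{B,\alpha}$.
\end{definition}

\begin{lemma}\label{weights}
{\rm1)} If $\deg_B\lambda\le d$ and $D$ has order at most $e$, then $\deg_B(\lambda D)\le d+e$. The part of weight $d+e$ of $\lambda D$ is the part of weight $d$ of $\lambda$ multiplied by $\sigma_B(D)$.

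{\rm2)} If $\varphi$ is an operator of order at most $j$ with coefficients in $\cF_B$, then $\deg_B\Phi(\varphi)\le j$.
\end{lemma}

\begin{proof}
The polynomial $\lambda_{B,\alpha}$ has degree at most $i$ if and only if $\pr_\alpha\lambda$ vanishes on $I^{i+1}$. In that case its part of degree $i$ records the induced map on $I^i/I^{i+1}$. The operator $D$ induces the map $I^{i+e}/I^{i+e+1}\to I^i/I^{i+1}$ given by the constant coefficient operator $\sigma_B(D)(\partial/\partial x)$. This proves 1).

By 1), it is enough to prove 2) for $\varphi=\eta\in\cF_B$. If $B=X$, then $I\eta=0$ and the claim is clear. Otherwise, the local formula for $C$ shows that $\ord_E(C\eta')+1\ge(\ord_E\eta'+1)/p$ for every form $\eta'$. For $h\in I^{(p-1)\alpha+1}$ we get
$$
w(C(h\eta))>\frac{(p-1)\alpha+1}{p}\ge\alpha,
$$
and so $\pr_\alpha C(h\eta)=0$.
\end{proof}

The following proposition is the main local step. Its point is that the set $\Psi$ and the number $N$ do not depend on $p$. The proof uses two known results.

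\smallskip
\noindent{\bf (A)} Let $f$ be a nonzero regular function on a normal complex variety, let $t\ge0$ be rational, and let $\cJ_t$ be the multiplier module of $f^t$. For $T$ suitably localized, every reduction of $\cJ_t$ is the test module of $f^t$. In particular, $C(f^{(p-1)t}\cJ_t)=\cJ_t$ if $(p-1)t$ is an integer. This is the comparison of multiplier ideals and test ideals \cite{Ta}, applied locally to the effective divisor $\Delta=t\,{\rm div}f-D_0$, where $D_0\le0$ is a canonical divisor. See \cite{BST} for the formulation in terms of modules.

\smallskip
\noindent{\bf (B)} A local section of a $\cD$-module direct image of the canonical sheaf of a smooth variety satisfies a Bernstein equation with respect to any function, and the Bernstein polynomial has rational roots. Indeed, such a direct image underlies a mixed Hodge module \cite{Sa}. For $\eta\in\cF_B$ and $f\in\cO$ not vanishing on $X$, this gives an identity of operators in $h$,
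\begin{equation}\label{bern}
b(z)\,f^zh\,\eta-f^{z+1}\bigl(D(z)h\bigr)\,\eta=d\bigl(f^z\zeta(z)(h)\bigr).
\end{equation}
Here $b$ is monic with rational roots, $D(z)$ has coefficients in $\cO[z]$, and $\zeta(z)$ depends polynomially on $z$.

\begin{proposition}\label{local}
For each pair $(B,\alpha)$ there are an integer $N\ge0$ and a finite set $\Psi$ of operators with coefficients in $\cF_B$ such that the following holds in all reductions with large $p\equiv1\pmod M$, for a suitable $M$.

{\rm1)} For $\psi\in\Psi$ one has $\deg_B\Phi(\psi)\le-N$. Terms of weight $-N$ occur only in the component $\Phi(\psi)_{B,\alpha}$.

{\rm2)} The coefficients of $y_1^{(p-1)\alpha-N}$ in the polynomials $\Phi(\psi)_{B,\alpha}$, $\psi\in\Psi$, span $W_\alpha$ over $K$.
\end{proposition}

\begin{proof}
Put $f=x_1$. We first find $N$ such that
\begin{equation}\label{onto}
\pr_\alpha C\bigl(f^{(p-1)\alpha-N}\cF_B\bigr)=Q_\alpha .
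\end{equation}
If $B=X$, then $\alpha=0$ and we take $N=0$, because $C$ is surjective on rational $n$-forms.

Let $B\ne X$, so that $\alpha>0$. Choose one polynomial $b$ for which (\ref{bern}) holds for a finite set of generators of $\cF_B$. Reduce (\ref{bern}), put $z=j$, and apply $C$. This gives
$$
C(f^j\cF_B)=C(f^{j+1}\cF_B)\qquad\mbox{if }j\ge0\mbox{ and }b(j)\not\equiv0\pmod p .
$$
(This is the observation from \cite{MTW}.) Let $M_0$ be a common denominator of $\alpha$ and the roots of $b$. Put $t=\alpha-1/(2M_0)>0$ and let $2M_0$ divide $M$. Let $N$ exceed the absolute values of all roots.

Write a root as $-\alpha'-i$ with $0\le\alpha'<1$ and $i\in\ZZ$. It is congruent to $(p-1)\alpha'-i$ modulo $p$. Either $\alpha'=\alpha$, or $|\alpha'-\alpha|\ge1/M_0$. In both cases, for large $p$, the root is not congruent to any $j$ with $(p-1)t\le j<(p-1)\alpha-N$. Apply (A) to the normalization of $X$ in $\CC(Y)$ and use (\ref{bertini}). We obtain
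$$
C\bigl(f^{(p-1)\alpha-N}\cF_B\bigr)=C\bigl(f^{(p-1)t}\cF_B\bigr)\supset\cF^{>t}\supset\cF^\alpha .
$$
This proves (\ref{onto}).

Choose $\eta_1,\dots,\eta_l\in\cF_B$ which span $\cF_B/I^{N+1}\cF_B$ over the subfield $\CC(u_1,\dots,u_s)$ of $\cO$. We may assume that their reductions span it over $k(u_1,\dots,u_s)$. Let $e_i\in W_\alpha$ be the coefficient of $y_1^{(p-1)\alpha-N}$ in $\Phi(\eta_i)_{B,\alpha}$. By Lemma~\ref{weights}, the submodule $I^{N+1}\cF_B$ contributes nothing to (\ref{onto}). Hence the images of the maps $e_i$ span $Q_\alpha$.

Next we remove the terms of higher weight. The Euler operator $\Theta=\sum x_i\,\partial/\partial x_i$ multiplies the term $\lambda_\beta y^\beta$ by $|\beta|$. On the terms of weight $-j$ of the component $\alpha'$, it therefore acts as $-\alpha'-j$ modulo $p$. These rational numbers are different for different pairs $(\alpha',j)$. Put
$$
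\Pi=\prod_{\substack{0\le j\le N,\ Q_{\alpha'}\ne0\\ (\alpha',j)\ne(\alpha,N)}}(\Theta+\alpha'+j).
$$
For large $p$, the operator $\Pi$ multiplies the terms of weight $-N$ of $\Phi(\eta_i)_{B,\alpha}$ by a nonzero constant. It annihilates all other terms of $\Phi(\eta_i)$ of weight at least $-N$.

Let $m=m(B,\alpha)$ and let $\Psi$ consist of the operators $\eta_i\,\Pi\,(\partial/\partial u)^\delta$ with $|\delta|\le m$. The derivations $\partial/\partial u_j$ act on each coefficient $\lambda_\beta$ separately, by composition. So 1) holds.

Let $W^{(j)}\subset W_\alpha$ be the $K$-span of the maps $e_i\circ(\partial/\partial u)^\delta$ with $|\delta|\le j$. One has $W^{(j)}=W^{(j+1)}$ for some $j<m$. This subspace is stable under composition with $K$ and with the $\partial/\partial u_i$. These generate the full matrix algebra ${\rm End}_{K^p}K$. Therefore $W^{(j)}=\Hom_K(F_*K,Q')$ for a subspace $Q'\subset Q_\alpha$. Since $Q'$ contains the images of all $e_i$, it equals $Q_\alpha$. This proves 2).
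\end{proof}

\begin{Proof} {\bf of Theorem~\ref{main}.}
Fix $B\in\cB$. The symbol embeds $R$ in $K[y]$, and the extension of their fields of fractions has degree $\gamma(B)$. Let $\cA$ be the integral closure of $R$ in $K[y]$. It is a graded ring and a finite $R$-module of rank $\gamma(B)$. It satisfies the hypotheses of Lemma~\ref{count} with $\gamma=\gamma(B)$.

Let $b_i$ be finitely many homogeneous generators of the $R$-module $\cA$, of degrees $d_i$. Choose $c_1\in K^*$ and operators $D_i$ of order at most $d_i$ on $U$ with $\sigma_B(D_i)=c_1b_i$. The conormal varieties of the members of $\cB$ are distinct, irreducible, conic, and of the same dimension. So there is an operator $D$ on $U$, of some order $e$, with $\sigma_B(D)\ne0$ and $\sigma_{B'}(D)=0$ for all other $B'\in\cB$.

Fix $\alpha$ and take $N$ and $\Psi$ from Proposition~\ref{local}. Choose $j\ge0$ and a regular function $c_2$ on $U$, nonzero on $B$, such that $\psi c_2\in\cM_j(U)$ for all $\psi\in\Psi$. Put
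$$
l=j+N+1,\qquad d=le-N,\qquad \psi'=\psi\,c_2D^l\in\cM_{j+le}(U).
$$
By Lemma~\ref{weights} and Proposition~\ref{local},
$$
\deg_B\Phi(\psi')\le d,\qquad \deg_{B'}\Phi(\psi')\le j+l(e-1)=d-1\quad\mbox{for }B'\ne B.
$$
By Lemma~\ref{approx}, there are a homogeneous $q\ne0$ and global sections $\varphi_{\psi,i}$ of $\cM$ with
$$
\psi'D_i\,q-\varphi_{\psi,i}\in\cM_{d+d_i+\deg q-1}(U).
$$
Put $\rho=c_1c_2\,\sigma_B(D)^l\sigma_B(q)\in K[y]$. This is a nonzero homogeneous polynomial.

Make these choices for all pairs $(B,\alpha)$. Fix $\eps>0$ and choose the elements of Lemma~\ref{count} in each algebra $\cA$. We take $T$ so large that all these data are defined over it, and that $\sum b_iT[\xi]$ is a ring containing the chosen elements.

Now consider a reduction. Let $H_\psi\in W_\alpha[y]$ be the part of weight $-N$ of $\Phi(\psi)_{B,\alpha}$. It is homogeneous of degree $(p-1)\alpha-N$. For a homogeneous element $b=\sum b_iq_i$, with homogeneous $q_i\in k[\xi]$, consider
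$$
\lambda_{\psi,b}=\sum_i\Phi(\varphi_{\psi,i})\,q_i\ \in\ H^0(A,F^*\cF).
$$
By Lemma~\ref{weights}, all its terms, along all members of $\cB$, have weight at most $d+\deg b+\deg q$. We call the part of exactly this weight its {\em top part}. In the component $(B,\alpha)$ the top part is
$$
\rho\,b\,H_\psi\pmod{y_1^p,\dots,y_r^p},
$$
and in all other components it is zero.

By Proposition~\ref{local}, we can select $m(B,\alpha)$ elements $\psi$ for which the coefficients $e_\psi$ of $y_1^{(p-1)\alpha-N}$ in $H_\psi$ form a basis of $W_\alpha$. (The selection may depend on the reduction.) The leading term of $\rho\,bH_\psi$ is then the product of the leading terms of $\rho$ and $b$ with $e_\psi y_1^{(p-1)\alpha-N}$.

Let $b$ run through the polynomials given by Lemma~\ref{count} for $\tau=1-\alpha$ and $c=\deg\rho$. All exponents of the leading term of $\rho\,bH_\psi$ are then less than $p$, so this term survives the truncation. The leading terms of the $b$ are independent over $k$, and the $e_\psi$ are independent over $K$. Hence the top parts of these sections $\lambda_{\psi,b}$ are independent over $k$.

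Top parts which belong to different pairs $(B,\alpha)$ lie in different components. So all the sections obtained, for all pairs together, are linearly independent: in a nontrivial relation, the part of the highest weight would give a relation between top parts. Thus
$$
\frac{h^0(F^*\cF)}{p^g}\ \ge\ \sum_{B\in\cB}\bigl(\gamma(B)-\eps\bigr)\sum_{0\le\alpha<1}m(B,\alpha)\frac{(1-\alpha)^{\dim B+1}}{(\dim B+1)!}-o(1).
$$
Compare this with (\ref{up}), let $p\to\infty$, and then let $\eps\to0$.
\end{Proof}

\section{The sum of the indices on a variety with icis}

Let $X\subset A$ be a subvariety of dimension $n\ge1$ and codimension $r\ge1$, all of whose singularities are {\bf icis}. Let $\cK_X$ be its dualizing sheaf and $\cN$ its normal bundle. Let $\omega\in V$ have only finitely many zeros on the smooth part of $X$. A general form has this property.

The index $\ind_P\omega$ of \cite{EGZ} is defined at every point of $X$. If $f_1,\dots,f_r$ are local equations of $X$, then by \cite[Theorem~1]{EGZ} it is the colength in $\cO_{X,P}$ of the ideal of maximal minors of the matrix $(df_1,\dots,df_r,\omega)$.

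\begin{theorem}\label{icis}
One has
$$
\sum_{P\in X}\ind_P\omega\ \le\ (n+1)!\,\chi(X,\cK_X).
$$
Equality holds if $X$ is a curve or a divisor.
\end{theorem}

\begin{proof}
The sum of the indices is the length of the degeneracy scheme of $\cN^*\oplus\cO_X\to\Omega^1_A|_X$. Since $X$ is Cohen--Macaulay, the Thom--Porteous formula shows that this length is
$$
\gamma:=\int_Xc(\cN^*)^{-1}.
$$
This is the top self-intersection of $\cO(1)$ on the bundle $\mathbb{P}(\cN)$ of one-dimensional quotients. For a curve it equals $\deg\cK_X$, and for a divisor it equals $X^{n+1}$. In both cases the Riemann--Roch theorem gives the asserted equality.

In general we may assume $\gamma>0$. The invariant vector fields generate $\cN$ outside a finite set. So $\cO(1)$ is nef, and it is big because $\gamma>0$. Choose invariant fields $y_1,\dots,y_r$ which form a basis of $\cN$ at the generic point. Then
$$
\cA=\bigoplus_jH^0(X,S^j\cN)\subset\CC(X)[y_1,\dots,y_r]
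$$
satisfies the hypotheses of Lemma~\ref{count}.

The image of $\cK_X\otimes R$ in $\bigoplus\cK_X\otimes S^j\cN$ is a coherent sheaf on $A\times V$, and its cokernel is supported at the singular points of $X$. By Serre's vanishing theorem over $V$, there is a very ample $L$ with
\begin{equation}\label{van}
H^i(X,\cK_X\otimes S^j\cN\otimes L)=0\qquad\mbox{for all }i>0,\ j\ge0.
\end{equation}
Apply this argument to a flat model over a finitely generated ring. By base change, (\ref{van}) then holds in all reductions. We also choose $L$ so that $\cK_X\otimes L$ has a nonzero section $\eta$.

Pass to a reduction. Let $J$ be the ideal of $X$, and let $J'=F^*J$ be the ideal generated by the $p$-th powers of its elements. Let $\cP$ be the divided power envelope of $J$ in $\cO_A$, with its filtration $J^{[j]}$. Since $X$ is a local complete intersection, $J^{[j]}/J^{[j+1]}$ is the $j$-th divided power of $\cN^*$ \cite[Chapter~I]{Be}. Therefore the sheaves $\cQ_j=\mathcal{E}xt^r(\cP/J^{[j+1]},\cO_A)$ fit into exact sequences
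$$
0\to\cQ_{j-1}\to\cQ_j\to\cK_X\otimes S^j\cN\to0.
$$
By (\ref{van}), for every $b\in H^0(S^j\cN)$ the section $\eta b$ lifts to $\cQ_j\otimes L$.

The ideal $J'$ maps to zero in $\cP$. Dualizing $\cO_A/J'\to\cP/J^{[j+1]}$, we get compatible maps
$$
\cQ_j\to\mathcal{E}xt^r(\cO_A/J',\cO_A)=F^*\cK_X.
$$
At the generic point of $X$, filter $F^*\cK_X$ by the annihilators of the ideals $J^{j+1}$. Let $x_i$ be generators of $J$ dual to the $y_i$. In $\cP$ one has $x^\beta=\beta!\,x^{[\beta]}$. So the induced map of the graded modules is, up to nonzero factors $\beta!$, reduction modulo $(y_1^p,\dots,y_r^p)$.

Let $b$ run through the polynomials of Lemma~\ref{count} for $\tau=1$ and $c=0$. The lifts of the sections $\eta b$ then have linearly independent images in $H^0(F^*\cK_X\otimes L)$. By Lemma~\ref{upper}, letting $p\to\infty$ and $\eps\to0$, we obtain
$$
\gamma/(n+1)!\le h^0(\cK_X\otimes P)
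$$
over $\CC$, for a general $P\in\Pic^0A$.

Finally, let $a:Y\to X$ be a resolution. The subsheaf $a_*\Omega^n_Y\subset\cK_X$ has finite colength. By the Grauert--Riemenschneider theorem and generic vanishing, $\cK_X\otimes P$ has no higher cohomology. Hence $h^0(\cK_X\otimes P)=\chi(X,\cK_X)$.
\end{proof}

\begin{remarks}
{\bf 1)} By the L\^e--Greuel formula, the index of a general form at a singular point $P$ is $\mu_P+\mu'_P$. Here $\mu_P$ and $\mu'_P$ are the Milnor numbers of $(X,P)$ and of its general hyperplane section. So Theorem~\ref{icis} bounds the singularities in any dimension and codimension:
$$
\gamma(X)+\sum_P(\mu_P+\mu_P')\le(n+1)!\,\chi(X,\cK_X).
$$

{\bf 2)} By a theorem of Weissauer \cite{We}, $\gamma(B)=0$ if and only if $B$ is invariant under a nonzero abelian subvariety. If $\chi^h(Y)=0$, Theorem~\ref{main} shows that every $B$ with positive spectral index has this property. For $B=X$ this is a theorem of Ein and Lazarsfeld \cite{EL}. For the ramification divisor, compare \cite{CDJ}. If $X$ is not invariant under a nonzero abelian subvariety, Corollary~\ref{RH} gives $\deg a\le(n+1)!\,\chi^h(Y)/\gamma(X)$.

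{\bf 3)} For $n=2$, Noether's formula turns the conclusion of Corollary~\ref{severi} into the Severi inequality $c_1^2\ge4\chi^h$. Pardini \cite{Pa} proved it for all minimal surfaces of maximal Albanese dimension. For $n\ge3$ we do not know whether the hypothesis on the rank of $da$ can be dropped. Our method uses only the spectral numbers below $1+s/2$, and a zero with $s\le n-2$ may have none.
\end{remarks}

\end{document}
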